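\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\AM}{\mathrm{AM}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\title{Properness of the K-energy in degenerating families\\ and compactness of cscK metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Consider a degenerating family of polarized manifolds with constant scalar curvature K\"ahler (cscK) metrics. We show that these metrics can lose volume only where the Weil--Petersson potential tends to $-\infty$. Along any sequence on which the potential stays bounded, they subconverge smoothly, outside sets of arbitrarily small volume, to cscK metrics on affine varieties. The dimension is arbitrary, and nothing is assumed about the Ricci curvature, the diameter, the Sobolev constant or the central fibre. This extends to all cscK families a non-collapsing criterion known for Calabi--Yau manifolds. It follows from a properness theorem for the K-energy that is uniform in the family.
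\end{abstract}

\section{Introduction and main results}

Let $(X,L)$ be a polarized manifold with a cscK metric in its class. Berman, Darvas and Lu \cite{BDL} proved that its K-energy is proper modulo automorphisms, and Chen and Cheng \cite{CC2} proved the converse. These theorems concern a fixed complex structure. To compactify the moduli space of cscK manifolds, one must also understand what happens when the complex structure degenerates. The comparison geometry of the Einstein case is then unavailable, and the metrics may collapse, as flat tori do. We show that collapsing is governed by a single function on the base, the fibrewise minimum of the K-energy.

Let $B$ be a connected complex manifold and $Z\subset B$ a proper analytic subset. A \emph{cscK family} is a smooth projective family $\pi:\mathcal X\to B\setminus Z$ with connected $n$-dimensional fibres, together with a line bundle $\mathcal L$ and a smooth metric on it whose curvature restricts to a cscK metric $\omega_s$ on each fibre $X_s$. The volume $V=\int_{X_s}\omega_s^n$ and the scalar curvature $\bar S$ do not depend on $s$. We do not require the family to extend over $Z$.

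The base carries the Weil--Petersson form $\omega_{\WP}\ge0$ of Fujiki and Schumacher \cite{FS}, recalled in \eqref{eq:wp}. A \emph{Weil--Petersson potential} is a plurisubharmonic (psh) function $m$ on $B$ with $i\partial\bar\partial m=\omega_{\WP}$ on $B\setminus Z$. By the Skoda--El Mir theorem, such potentials exist locally whenever $\omega_{\WP}$ has finite mass near $Z$. We fix one.

\begin{theorem}\label{thm:main}
Let $s_i\in B\setminus Z$ converge in $B$, and suppose that $\inf_i m(s_i)>-\infty$. After passing to a subsequence, the following holds. For every $\eta>0$ there are a smooth affine variety $Y$, possibly disconnected, a K\"ahler metric $\omega_Y$ on $Y$ with
\[
S(\omega_Y)=\bar S,\qquad \int_Y\omega_Y^n\ge(1-\eta)V,
\]
and holomorphic open embeddings $\iota_i:U_i\to X_{s_i}$ of open sets exhausting $Y$, such that $\iota_i^*\omega_{s_i}\to\omega_Y$ in $C^\infty_{loc}(Y)$.
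\end{theorem}

When this conclusion holds we say that \emph{no volume is lost}. Applying Cheeger--Gromov compactness where the harmonic radius is at least $1/j$, and letting $j\to\infty$, one then obtains a limiting cscK manifold with countably many components and total volume exactly $V$.

Theorem \ref{thm:main} comes from an estimate for arbitrary K\"ahler metrics on the fibres. Normalize the K-energy $\cM$ of $X_s$ so that its minimum is $m(s)$. Let $e^{-\varphi}$ be a positively curved metric on $L_s=\mathcal L|_{X_s}$, with curvature $\omega_\varphi$, and put $\mu_\varphi=V^{-1}\omega_\varphi^n$. If $(t_a)$ is an orthonormal basis of $H^0(K_{X_s}+pL_s)$ for the norm $\int|t|^2e^{-p\varphi}$, write
\[
\beta_p(\varphi)=\sum_a|t_a|^2e^{-p\varphi},\qquad
\theta_p(\varphi)=i\partial\bar\partial\log\sum_a|t_a|^2
\]
for the Bergman measure and the Bergman metric.

\begin{theorem}\label{thm:proper}
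Given a compact set $B'\subset B$ and $D,\eta>0$, there are $p\in\mathbb N$ and $c>0$ such that $K_{X_s}+pL_s$ is very ample for all $s$ and the following holds. If $s\in B'\setminus Z$, $m(s)\ge-D$ and $\cM(\varphi)\le D$, then
\[
\beta_p(\varphi)\ge c\,\mu_\varphi\qquad\text{and}\qquad \theta_p(\varphi)^n\ge c\,\mu_\varphi
\]
outside a set of $\mu_\varphi$-measure at most $\eta$.
\end{theorem}

This is a partial $C^0$ estimate in measure with no curvature hypothesis. It is also a form of properness that survives degeneration: on most of its volume, a metric of bounded K-energy is controlled by a projective embedding of bounded degree.

\begin{corollary}
If $m$ is locally bounded, then no volume is lost along any sequence converging in $B$. If $B$ is a disc, $Z=\{0\}$ and $\int_{0<|s|<1/2}\log|s|^{-1}\,\omega_{\WP}<\infty$, then no volume is lost along almost every ray to $0$.
\end{corollary}

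For the second statement, note that the logarithmic potential of $\omega_{\WP}$ is finite at $0$. A subharmonic function that is finite at a point is bounded near that point on almost every ray.

\paragraph{Further relations to previous results.}
For Calabi--Yau families over a disc, $m$ is the potential $-\log\int i^{n^2}\Omega_s\wedge\bar\Omega_s$ of Hodge theory. There the equivalence between boundedness of $m$, finite Weil--Petersson distance and non-collapsing comes from work of Wang \cite{Wa}, Tosatti \cite{To} and Takayama \cite{Ta}. Thus the hypothesis of Theorem \ref{thm:main} cannot be dropped, and it is necessary in that case. For K\"ahler--Einstein families with nonzero Einstein constant, see \cite{DS,LWX,SSW}. In \cite{LWX,SSW}, control of the potential is deduced from control of the metrics, while we argue in the other direction.

Earlier compactness theorems for degenerating cscK metrics assume a Sobolev inequality or another non-collapsing condition \cite{TV,CW,ZZ}, or a log terminal central fibre with coercive K-energy \cite{PTT}. Our conclusion is weaker than theirs in one respect: we say nothing about the discarded set of small volume, so we do not obtain Gromov--Hausdorff convergence. We also do not know whether the limit has finitely many components, or whether the converse of Theorem \ref{thm:main} holds in general.

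The proof relies on the convexity theorem of Berman and Berndtsson \cite{BB}, on positivity of direct images \cite{Bn,BP}, on the estimates of Chen and Cheng \cite{CC1,CC2}, and on a recent variational principle of K. Zhang \cite{Zh}. Other borrowed ideas are credited where they appear.

\section{Preliminaries}

By Matsusaka's theorem we may replace $\mathcal L$ by a multiple and assume that $L$ and $L\pm K$ are very ample on every fibre $(X,L)$, where $K=K_X$. A constant is \emph{universal} if it depends only on $n$ and on a bound for the numbers $|K^j\cdot L^{n-j}|/L^n$. Universal constants can be kept unchanged when $L$ is replaced by a multiple.

\subsection{Weights and envelopes}

We write $dd^c=i\partial\bar\partial$ and describe metrics on line bundles by their weights. The logarithm of a volume form is a weight on $K$. Let $\cH$ be the space of smooth weights on $L$ with $\omega_\varphi=dd^c\varphi>0$, and $\cH^{1,1}$ the space of psh weights with bounded $dd^c\varphi$. Each element of $\cH^{1,1}$ is a uniform limit of elements of $\cH$ whose curvature forms converge boundedly almost everywhere. For $\varphi\in\cH$ we put $\Delta=\tr_{\omega_\varphi}dd^c$ and $S=\tr_{\omega_\varphi}\Ric$. We scale the Riemannian metric so that its Laplacian is $\Delta$. The pseudo-norms $d_1$ and $I$ below are Darvas' distance and Aubin's functional; they satisfy $I\le C_nd_1$ \cite{Da}.

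For a continuous weight $w$ on an ample bundle, $P(w)$ denotes the largest psh weight below $w$. It is continuous, and its Monge--Amp\`ere measure is carried by $\{P(w)=w\}$. If $w$ is smooth, then $dd^cw\ge0$ on this set and the measure is the restriction of $(dd^cw)^n$ \cite{Be}.

\begin{lemma}\label{lem:contact}
\textup{(a)} Let $\varphi\in\cH^{1,1}$, and let $\psi$ be a continuous psh weight on a bundle $H$ with $\gamma L-H$ ample. Then
$\mu_\varphi\{P(\gamma\varphi-\psi)=\gamma\varphi-\psi\}\ge(\gamma L-H)^n/(\gamma L)^n$.

\textup{(b)} Let $\varphi\in\cH$ satisfy $\pm S\ge-b$, for one choice of sign. If $\gamma$ is large in terms of $b$, $\eta$ and universal constants, then $w=\gamma\varphi\pm\log\mu_\varphi$ equals $P(w)$ outside $\mu_\varphi$-measure $\eta$.

\textup{(c)} Let $\varphi\in\cH$, and let $u$ be smooth with $|\Delta u|\le\gamma/2$. Then $w=\gamma\varphi+u$ equals $P(w)$ outside $\mu_\varphi$-measure $2\gamma^{-2}\int(\Delta u)^2d\mu_\varphi$.
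\end{lemma}

\begin{proof}
In (a), the psh weight $P(\gamma\varphi-\psi)+\psi$ lies below $\gamma\varphi$. On the set where they agree, its Monge--Amp\`ere measure is therefore at most that of $\gamma\varphi$. This gives the claim.

In (b) and (c), the arithmetic--geometric mean inequality bounds the volume of the bundle by $\int_{\{P(w)=w\}}(\tr_{\omega_\varphi}dd^cw/n)^n\omega_\varphi^n$. In (b) the trace is at most $\gamma n+b$, and the volume is at least $(\gamma^n-C\gamma^{n-1})V$. In (c), put $y=\Delta u/\gamma$ and use $\frac12\le(1+y/n)^n\le1+y+y^2$ and $\int y\,d\mu_\varphi=0$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $\varphi,\varphi'\in\cH^{1,1}$. Let $q=\psi_1-\psi_2$, where $\psi_1,\psi_2$ are continuous psh weights on an ample bundle $H$ with $\gamma L-H$ nef. Then for $a\in\mathbb R$ and $b>0$,
\[
\mu_\varphi\{q\ge a-b\}\ \ge\ \mu_{\varphi'}\{q\ge a\}-C_n\big(\gamma\, d_1(\varphi,\varphi')/b\big)^{1/2}.
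\]
\end{lemma}

\begin{proof}
By uniform approximation we may take $\psi_1,\psi_2$ smooth. Put $T=V^{-1}\sum_j\omega_\varphi^j\wedge\omega_{\varphi'}^{n-1-j}$ and $v=f'(q)$, where $f''=b^{-1}1_{[a-b,a]}$ and $f'(-\infty)=0$. From $\int dd^cf(q)\wedge T=0$ we get
\[
\int dv\wedge d^cv\wedge T\le b^{-1}\int dd^c\psi_2\wedge T\le n\gamma/b.
\]
Now $\int v\,d(\mu_\varphi-\mu_{\varphi'})=-\int dv\wedge d^c(\varphi-\varphi')\wedge T$. By Cauchy--Schwarz, this is at most $(n\gamma I(\varphi,\varphi')/b)^{1/2}$ in absolute value.
\end{proof}

\subsection{The K-energy in families}

Let $\Phi^0$ be the weight on $\mathcal L$ that defines the cscK metrics, and $\mu_s=V^{-1}\omega_s^n$. Up to a positive constant factor, the Weil--Petersson form is \cite{FS}
\begin{equation}\label{eq:wp}
\omega_{\WP}=V^{-1}\pi_*\Big(dd^c\Psi\wedge(dd^c\Phi)^n+\frac{\bar S}{n+1}(dd^c\Phi)^{n+1}\Big),\qquad \Phi=\Phi^0,\ \ \Psi=\log\mu_s .
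\end{equation}
Let $\AM$ and $\AM_{\Ric}$ be the Monge--Amp\`ere energy and its contracted version, as in \cite{BDL}, based at $\Phi^0|_{X_s}$. For weights $\Psi$ on $K$ and $\varphi$ on $L$, set
\[
\cM(\Psi,\varphi)=m(s)+\int(\Psi-\log\mu_s)\,d\mu_\varphi+\bar S\,\AM(\varphi)-n\,\AM_{\Ric\omega_s}(\varphi).
\]
The K-energy is $\cM(\varphi)=\cM(\log\mu_\varphi,\varphi)$, and its differential is $(\bar S-S)\mu_\varphi$. It is convex and continuous along the weak geodesic joining two points of $\cH$. Its slope at an endpoint is at least the one given by the differential, so $\cM\ge m(s)$ on $X_s$ \cite{BB}.

If $\Phi$ is a continuous psh weight on $\mathcal L$ and $\Psi$ is a continuous quasi-psh weight on the relative canonical bundle, then $dd^c$ of $s\mapsto\cM(\Psi_s,\varphi_s)$ is the fibre integral in \eqref{eq:wp}. This is the usual curvature formula for Deligne pairings; compare \cite[Section 3]{BB}.

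A \emph{state of level $\gamma$} for $\varphi$ is a measure $\nu=e^{\chi-\gamma\varphi}$, where $\chi$ is a continuous psh weight on $K+\gamma L$. It is also a state of every higher level. We put
\[
G(\nu,\varphi)=\int_X\log(1+\nu/\mu_\varphi)\,d\mu_\varphi .
\]
If $\nu(X)\le N$ and $R\ge1$, Jensen's inequality gives
\begin{equation}\label{eq:G}
G(\nu,\varphi)\le\log(1+N),\qquad
G(R\nu,\varphi)\le\mu_\varphi\{R\nu\ge\mu_\varphi\}\log R+\log(2+2N).
\end{equation}

Let $W$ be a compact smoothly bounded plane domain mapped holomorphically to $B\setminus Z$. We call a psh weight $\Phi=(\varphi_z)$ on $\mathcal L$ over $W$ a \emph{solution} if $dd^c\Phi$ is bounded and $(dd^c\Phi)^{n+1}=0$. Smooth, fibrewise positive boundary data always extend to a solution \cite{Ch,Bo}. The next lemma retains a term that appears in \cite{BB} as a truncation device.

\begin{lemma}\label{lem:sub}
Let $\Phi$ be a solution over $W$. Let $\nu_z=e^{\chi_z-\gamma\varphi_z}$, where $\chi$ is continuous and psh on the total space over $W$. Then, at each interior point, $\cM(\varphi_z)+G(\nu_z,\varphi_z)$ is at most the average of its boundary values for harmonic measure. The same holds for $\cM(\varphi_z)$.
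\end{lemma}

\begin{proof}
Let $\hat\beta_k$ be $\beta_k(\varphi_z)$ scaled to mass one, and $\Psi_k=\log(\hat\beta_k+\nu)$ for $k\ge\gamma$. By \cite{Bn}, $\Psi_k+k\Phi$ is psh. Since $(dd^c\Phi)^{n+1}=0$, the continuous function $\cM(\Psi_k,\varphi_z)$ is subharmonic. By \cite[Theorem 2.1]{BB}, the densities $\hat\beta_k$ are uniformly bounded and converge to $\mu_{\varphi_z}$ in $L^1$ on each fibre. Let $k\to\infty$. For the last statement, multiply any such $\nu$ by a constant tending to $0$.
\end{proof}

\subsection{Extension of states}

The following is a boundary version of the $L^{2/l}$ extension theorem of Berndtsson and P\u aun \cite{BP}, proved by their iteration.

\begin{lemma}\label{lem:extend}
Let $\Phi$ be a continuous psh weight over the closed unit disc, and $\nu$ a state of level $\gamma$ for $\varphi_0$ with mass at most $1$. There are states $\nu_z=e^{\chi_z-\gamma\varphi_z}$, with $\chi$ continuous and psh on the total space, such that $\nu_0\ge\nu/2$ and $\nu_z$ has mass $1$ for $|z|=1$.
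\end{lemma}

\begin{proof}
Let $\oint$ denote the boundary average. We first note an $L^2$ statement. On a direct image $\pi_*(K+F)$, with the $L^2$ norms of a continuous psh weight on $F$, each vector $s$ over $0$ has an extension $\mathsf S$ in the Hardy space with $\oint\|\mathsf S\|^2\le\|s\|^2$. Indeed, let $\mathsf S$ be the minimal extension. Then $\xi=\langle\cdot,\mathsf S\rangle$ annihilates sections vanishing at $0$, so it is the boundary value of a holomorphic dual section. By \cite{Bn}, $\|\xi\|^2$ is subharmonic. Hence $\oint\|\mathsf S\|^2=\xi_0(s)\le(\oint\|\mathsf S\|^2)^{1/2}\|s\|$.

Approximate the weight of $\nu$ uniformly by $l^{-1}\log|s|^2$, where $s$ is a finite system of sections of $l(K+\gamma L)$. Put $I_0=\int|s|^{2/l}e^{-\gamma\varphi_0}$. For an extension $\mathsf S$ of $s$, holomorphic near the closed disc, put $I(\mathsf S)=\oint\int|\mathsf S|^{2/l}e^{-\gamma\varphi_z}$. Fix a system $\mathsf S^0$ without common zeros. Apply the $L^2$ statement with the weight
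\[
(1-1/l)\log(|\mathsf S|^2+\delta|\mathsf S^0|^2)+\gamma\Phi
\]
and use H\"older's inequality. As $\delta\to0$ we get $\inf I\le I_0^{1/l}I(\mathsf S)^{1-1/l}$, and so $\inf I\le I_0$.

Take $\chi=l^{-1}\log(|\mathsf S|^2+\delta|\mathsf S^0|^2)$ with $\mathsf S$ nearly minimal and $\delta$ small. Subtract from $\chi$ the harmonic function with boundary values $\log\int e^{\chi_z-\gamma\varphi_z}$. By Jensen's inequality its value at $0$ is at most a small positive error.
\end{proof}

\section{Properness in families}

\paragraph{Outline of the proof of Theorem \ref{thm:proper}.}
We join $\varphi$ to a compact family of cscK metrics by a solution $\Phi$, and study an interior value $\varphi_*$. If $\varphi_*$ were collapsed, it would carry many sharply peaked states living on disjoint sets. Extending these to the boundary, we would contradict Lemma \ref{lem:sub}. We test collapsing on a nearby metric $\varphi'$ of bounded scalar curvature, where the absence of collapsing produces holomorphic sections. A second use of Lemma \ref{lem:sub} carries the resulting estimate from $\varphi_*$ to $\varphi$.

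\medskip
We need three results on a single fibre, proved afterwards.

\begin{proposition}\label{prop:state}
Let $\varphi\in\cH^{1,1}$ satisfy $\cM(\varphi)\le\min\cM+D$, and let $\eta>0$. There is a state $\nu$ of level $\gamma$ with $\nu(X)\le1$ and $\nu\ge c\mu_\varphi$ outside $\mu_\varphi$-measure $\eta$. Here $\gamma$ and $c>0$ depend only on $D$, $\eta$ and universal constants.
\end{proposition}

\begin{lemma}\label{lem:near}
Let $\varphi$ be as above and $\varepsilon>0$. There are a positive integer $A\le A_0(D,\varepsilon)$ and $\varphi'\in\cH$ with $d_1(\varphi,\varphi')\le\varepsilon/A$ and $|S(\varphi')|\le bA$, where $b$ is universal.
\end{lemma}

\begin{proposition}\label{prop:heat}
Let $\varphi\in\cH$ have $|S|\le b$. Let $\eta,\delta\in(0,\frac12)$ and $\cR=(1-\eta^2\Delta)^{-1}$. Suppose that all disjoint Borel sets $E_j$ with $\mu_\varphi(E_j)\le\delta$ satisfy
\begin{equation}\label{eq:NC}
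\mu_\varphi\{\sup\nolimits_j\cR1_{E_j}>7/8\}\le8\eta .
\end{equation}
Then for some $k\le k_0$ there is a basis $(s_a)$ of $H^0(K+kL)$ such that $dd^c\log\sum|s_a|^2\ge\omega_\varphi$ outside $\mu_\varphi$-measure $C\sqrt\eta$. Here $C$ depends only on $b$ and universal constants, while $k_0$ also depends on $\eta,\delta,V$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:proper}]
\emph{Step 1: the solution.} Near any point of $B$ we can choose coordinates so that each nearby $s$ lies in a coordinate disc that meets $Z$ in finitely many points and has its boundary $\Gamma_0$ in a fixed compact subset of $B\setminus Z$. Finitely many such neighbourhoods cover $B'$. Increasing $D$, we may assume $m\le D$ on all these discs.

Let $W$ be the disc through $s$, with a small disc about $s$ and much smaller discs about the points of $Z$ removed. Let $\Gamma_1$ be the circle about $s$, and $\Gamma_2$ the union of the other new circles. When the radii are small, there is $z_*\in W$ close to $s$, with $m(z_*)\ge-D-1$, at which the harmonic measure of $\Gamma_1$ is $1/2$ and that of $\Gamma_2$ is at most $1/10$.

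Extend $\varphi$ smoothly to nearby fibres. Let $\Phi$ be the solution equal to this extension over $\Gamma_1$ and to $\Phi^0$ over $\Gamma_0\cup\Gamma_2$. We may assume $\cM\le D+1$ on $\partial W$, and then the same bound holds on $W$ by Lemma \ref{lem:sub}. Write $\varphi_*=\varphi_{z_*}$, $\mu_*=\mu_{\varphi_*}$ and $D_1=2D+2$, so that $\cM(\varphi_*)\le\min\cM+D_1$. No constant below depends on $s$, on $\varphi$ or on the radii.

Over $\Gamma_0$ the sub-mean value inequality gives $\nu\le C_0\gamma^n\nu(X_z)\mu_z$ for every state of level $\gamma$, with a fixed $C_0\ge1$. We claim that any states $\nu_1,\dots,\nu_N$ for $\varphi_*$, of level $\gamma$ and mass at most $1$, satisfy
\begin{equation}\label{eq:key}
G\Big(\frac{\max_j\nu_j}{2C_0\gamma^nN^{3/5}},\varphi_*\Big)\le D_1+\log2 .
\end{equation}
Let $\log w$ be harmonic on $W$, with $w=(C_0\gamma^n)^{-1}$ on $\Gamma_0$ and $w=N^{-1}$ on $\Gamma_1\cup\Gamma_2$. Then $w(z_*)\ge(C_0\gamma^nN^{3/5})^{-1}$. Pull everything back to the universal cover $\{|\tau|<1\}$ of the interior of $W$, with $0$ lying over $z_*$. Extend each $\nu_j$ over $\{|\tau|\le r\}$ by Lemma \ref{lem:extend}, and apply Lemma \ref{lem:sub} to $w\max_j\nu_j$. On $|\tau|=r$, the mass of this state is at most
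\[
w(z)\min\big\{N,\ C\,\gamma^n\big\},
\]
where $C$ tends to $C_0$ as the image point $z$ tends to $\Gamma_0$. As $r\to1$ the image point tends to $\partial W$ in measure. So the average of $G$ over the circle is at most $\log2+o(1)$ by \eqref{eq:G}, and \eqref{eq:key} follows.

\emph{Step 2: a nearby regular metric.} Fix a small $\eta_1>0$. Let $\gamma_1,c_1$ be given by Proposition \ref{prop:state} for $(D_1,\eta_1)$. We take $\gamma_1$ large enough for Lemma \ref{lem:contact}(b), with $\eta_1$ and the constant $b$ of Lemma \ref{lem:near}. Next choose $\eta$ small in terms of $\eta_1c_1$, and then $\varepsilon$ small in terms of all of these.

Apply Lemma \ref{lem:near} to $\varphi_*$, and replace $L$ by $AL$. We obtain $\varphi'\in\cH$ with
\[
|S(\varphi')|\le b,\qquad d_1(\varphi_*,\varphi')\le\varepsilon .
\]
The K-energy is unchanged by this rescaling, and $C_0$ changes by a bounded factor. Put $\mu'=\mu_{\varphi'}$.

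Let $\nu$ be the state for $\varphi_*$ given by Proposition \ref{prop:state} with parameter $\eta_1$. By Lemma \ref{lem:contact}(b) there is a state $\nu'\le\mu'$ for $\varphi'$ that equals $\mu'$ outside $\mu'$-measure $\eta_1$. The function $q=\log(\nu'/\nu)$ is a difference of psh weights on $K+2\gamma_1L$. Markov's inequality gives $\mu'\{q\ge\log\eta_1\}\ge1-2\eta_1$. By Lemma \ref{lem:transfer}, $\mu_*\{q\ge\log\eta_1-1\}\ge1-3\eta_1$. Therefore
\begin{equation}\label{eq:dom}
\mu_*\le\frac{e}{c_1\eta_1}\,\mu'\qquad\text{outside $\mu_*$-measure }4\eta_1 .
\end{equation}

\emph{Step 3: $\varphi'$ satisfies \eqref{eq:NC}.} Now let $\nu$, of level $\gamma$, be the state given by Proposition \ref{prop:state} with parameter $\eta$. Let $a$ be a large integer and $\delta=\eta e^{-a}$. It suffices to treat finitely many sets $E_j$.

Since $\sum_j\cR1_{E_j}\le1$, at most $e^a$ of the sets have $\int\cR1_{E_j}d\nu>e^{-a}$. By Markov's inequality these contribute at most $2\eta$ to \eqref{eq:NC}, and we discard them. Merge the others into $N\le e^a+1$ groups, for each of which this integral is at most $2e^{-a}$. Smooth the indicator functions of the groups by the heat flow for a short time. This gives $h_1,\dots,h_N\ge0$ with $\sum h_j\le1$, such that $u_j=\cR h_j$ satisfies $\int u_jd\nu\le3e^{-a}$. It now suffices to show $\mu'\{\max u_j\ge5/6\}\le6\eta$.

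We have $\Delta u_j=\eta^{-2}(u_j-h_j)$, so $\sum_j(\Delta u_j)^2\le2\eta^{-4}$. Put $\gamma_2=\lceil2\eta^{-5/2}\rceil$ and
\[
q_j=P(\gamma_2\varphi'+u_j)-\gamma_2\varphi' .
\]
Then $0\le q_j\le u_j\le1$. By Lemma \ref{lem:contact}(c), $q_j=u_j$ for all $j$ outside $\mu'$-measure $\eta$. Applying Lemma \ref{lem:transfer} to $\max q_j$, we get
\[
\mu'\{\max u_j\ge5/6\}\le\mu_*\{\max q_j\ge3/4\}+2\eta .
\]

Put $\gamma_3=\lceil n/\eta\rceil a\gamma_2$ and $\Theta=P(\gamma_3\varphi_*-a\gamma_2\varphi')$. The measures
\[
\nu_j=\nu\exp\big(\Theta+a(q_j+\gamma_2\varphi')-\gamma_3\varphi_*\big)
\]
are states of level $\gamma+\gamma_3$ for $\varphi_*$. They satisfy $\nu_j\le e^{aq_j}\nu$. By Lemma \ref{lem:contact}(a), equality holds for all $j$ outside $\mu_*$-measure $\eta$. Since $e^{aq_j}\le1+e^aq_j$, each $\nu_j$ has mass at most $4$.

Outside $\mu_*$-measure $2\eta$, the condition $\max q_j\ge3/4$ implies $\max\nu_j\ge ce^{3a/4}\mu_*$. Hence \eqref{eq:key}, applied to the states $\nu_j/4$, gives
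\[
\big(\mu_*\{\max q_j\ge3/4\}-2\eta\big)\big((\tfrac34-\tfrac35)a-n\log a-C\big)\le D_1+\log2,
\]
where $C$ does not depend on $a$. For large $a$ we conclude that $\mu_*\{\max q_j\ge3/4\}\le3\eta$. This proves \eqref{eq:NC}.

\emph{Step 4: sections at $z_*$.} Proposition \ref{prop:heat} and \eqref{eq:dom} give a weight $\psi=\log\sum|s_a|^2$ on $H=K+kL$, with $k\le k_0$, such that $\theta=dd^c\psi$ satisfies $\theta^n\ge c\mu_*$ outside $\mu_*$-measure $5\eta_1$.

For large $p$ divisible by $n+2$, define
\[
\mathcal D(\varphi)=\big(\beta_p(\varphi)^{n+1}\theta_p(\varphi)^n\big)^{1/(n+2)} .
\]
Up to a constant, $\mathcal D^{n+2}e^{(n+1)p\varphi}$ is the squared norm of the Wronskian at $x$, viewed as a linear form on $\Lambda^{n+1}H^0(K+pL)$. By \cite{Bn}, its logarithm is psh on the total space over $W$. So $\mathcal D(\varphi_z)$ is a family of states to which Lemma \ref{lem:sub} applies. By H\"older's inequality its mass is at most a constant $C_p$.

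Let $\Theta'=P(p\varphi_*-(n+2)\psi)$. For $p$ large, $\Theta'$ equals its obstacle outside $\mu_*$-measure $\eta_1$, by Lemma \ref{lem:contact}(a). Let $x$ be a point where this is so. After a unitary change of basis, $s_a(x)=0$ for $a\ge1$ and $ds_a(x)=0$ for $a>n$. After an arbitrarily small further perturbation, $s_1,\dots,s_n$ cut out a finite reduced set containing $x$.

Apply the Ohsawa--Takegoshi--Manivel theorem \cite{De} to this set and to the weight $\Theta''=(n+1)\psi+\Theta'$ on $pL-H$, whose curvature is at least $(n+1)\theta$. It gives $\sigma\in H^0(K+pL-H)$ with
\[
\int|\sigma|^2e^{-\Theta''}\le1,\qquad |\sigma|^2e^{-\Theta''}(x)\ge c_n\theta^n(x).
\]
We have $\Theta''+\psi\le p\varphi_*$, with equality at $x$. Thus $\sigma s_0,\dots,\sigma s_n$ have norm at most $1$, and their Wronskian is $\sigma^{n+1}$ times that of $s_0,\dots,s_n$. It follows that $\mathcal D(\varphi_*)\ge c_n\theta^n$ at $x$. Hence $\mathcal D(\varphi_*)\ge c\mu_*$ outside $\mu_*$-measure $6\eta_1$.

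Since $A\le A_0$, we can return to the original polarization and use a single level $p$ for all values of $A$ and $k$.

\emph{Step 5: back to $\varphi$.} For $R\ge1$ we have $G(R\mathcal D(\varphi_*),\varphi_*)\ge(1-6\eta_1)\log R-C$. Apply Lemma \ref{lem:sub} on $W$. Over $\Gamma_0\cup\Gamma_2$ we use $G\le\log(1+RC_p)$. Letting the radius of $\Gamma_1$ tend to $0$, we get
\[
(1-6\eta_1)\log R-C\le D_1+\tfrac12\log(1+RC_p)+\tfrac12G(R\mathcal D(\varphi),\varphi).
\]
For a large fixed $R$, \eqref{eq:G} now gives $\mathcal D(\varphi)\ge\mu_\varphi/R$ outside $\mu_\varphi$-measure $13\eta_1$. By Markov's inequality, $\beta_p$ and $\theta_p^n$ are at most $C\mu_\varphi$ outside measure $2\eta_1$. Both are therefore bounded below outside measure $15\eta_1$. As $\eta_1$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:near}]
We use \cite[Propositions 3.1 and 5.2]{Zh} with $p=1$, in the following form. If $u\in\cH$ and $\cM\ge\cM(u)-\sigma d_1(u,\cdot)-\kappa$, then there is $\varphi'\in\cH$ with $d_1(u,\varphi')\le C\sqrt\kappa$ and $|S(\varphi')-\bar S|\le\sigma+C\sqrt\kappa$, where $C$ is an absolute constant. The hypothesis need only be checked on $\cH$, by the approximation theorem of \cite{BDL17}.

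The function $e(A)=\inf_{u\in\cH}(\cM(u)+Ad_1(\varphi,u))$ is nondecreasing and takes values in an interval of length $D$. So $e(2A)-e(A)\le\varepsilon/4$ for some $A=2^j$ with $j\le4D/\varepsilon+1$. Choose $u$ attaining $e(2A)$ up to an error $\kappa\le\varepsilon/4$. Then $Ad_1(\varphi,u)\le\varepsilon/2$, and $\cM\ge\cM(u)-2Ad_1(u,\cdot)-\kappa$. Take $\kappa$ small.
\end{proof}

For Proposition \ref{prop:state} we first solve an auxiliary equation. A closely related equation is studied by Sha \cite{Sha}. The $C^0$ estimate below uses the auxiliary Monge--Amp\`ere equation of \cite{CC1}.

\begin{lemma}\label{lem:solve}
For every smooth positive probability measure $\Omega$ there is $u\in\cH$ with $(S(u)-\bar S+1)\mu_u=\Omega$. For any fixed $\varphi\in\cH$, it minimizes
\[
F_\Omega(u)=\cM(u)+\int(u-\varphi)\,d\Omega-\AM(u)+\AM(\varphi),
\]
and locally it can be chosen to depend smoothly on $\Omega$.
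\end{lemma}

\begin{proof}
Choose $A_0\ge1$ with $\Omega_0=(S(\varphi)-\bar S+A_0)\mu_\varphi>0$. Join $\Omega_0$ to $\Omega$ by a line segment $\Omega_r$, of mass $A_r\ge1$, and consider
\[
(S(u)-\bar S+A_r)\mu_u=\Omega_r .
\]
This is the critical point equation of $\cM(u)+\int(u-\varphi)d\Omega_r-A_r\AM(u)$, which is convex along weak geodesics. So solutions are minimizers. The Hessian at a solution is $\int|\bar\partial\nabla^{1,0}v|^2d\mu_u+\int|\nabla v|^2d\Omega_r$. This gives openness and smooth dependence.

For closedness, normalize $\sup(u-\varphi)=0$. Since $u$ is a minimizer and $\cM$ is bounded below, $\AM(u)$ and $\cM(u)$ are bounded. So the entropy is bounded too. Put $f=\log(\mu_u/\mu_\varphi)$. Then $-C\le S(u)\le C+Ce^{-f}$ and $\Delta_uf=-S(u)+\tr_{\omega_u}\Ric\omega_\varphi$. For large $\lambda$, the function $v=\log(1+e^f)-\lambda(u-\varphi)\ge0$ therefore satisfies
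\[
\Delta_uv\ge\tr_{\omega_u}\omega_\varphi-C,\qquad\int v\,d\mu_u\le C .
\]
Let $\psi$ be the $\omega_\varphi$-psh function with $\sup\psi=0$ whose Monge--Amp\`ere measure is proportional to $(1+v)\mu_u$. For $0<\epsilon\le1$, the arithmetic--geometric mean inequality gives $v\le C_\epsilon$ at a maximum point of $v+\epsilon\psi$. Hence $v\le C_\epsilon-\epsilon\psi$ everywhere. For small $\epsilon$, Skoda's uniform integrability bounds $(1+v)e^f$ in $L^2$. By Ko\l odziej's theorem \cite{Ko}, $\psi$ is bounded, and so is $v$.

The minimum principle for $f+\lambda(u-\varphi)$ now bounds $f$ from below. So $S(u)$ is bounded. Normalized potentials with bounded scalar curvature and entropy are uniformly K\"ahler and bounded in every $W^{4,q}$ \cite{CC2}. Higher estimates follow by bootstrapping.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:state}]
By approximation we may assume $\varphi\in\cH$. By $L^1$-compactness of normalized psh weights, there are smooth positive probability measures $\Omega_1,\dots,\Omega_N$ with
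\[
\max_j\int(u-\varphi)\,d\Omega_j\ge\sup(u-\varphi)-1\qquad\text{for all }u\in\cH.
\]
Let $\Omega$ maximize $\min F_\Omega$ over their convex hull. Let $u$ be given by Lemma \ref{lem:solve}, normalized by $\int(u-\varphi)d\Omega=0$. Differentiating in $\Omega$ gives $\int(u-\varphi)d\Omega_j\le0$ for all $j$. Thus
\[
u\le\varphi+1,\qquad S(u)\ge\bar S-1,\qquad \AM(\varphi)-\AM(u)\le D,
\]
where the last inequality follows from $F_\Omega(u)\le F_\Omega(\varphi)$.

Let $u_t$ be the weak geodesic from $u$ to $\varphi+1$, and $v=\dot u_0$. Then $0\le v\le\varphi+1-u$. Hence $\int v\,d\Omega\le1$, and $\int v\,d\mu_u=\AM(\varphi+1)-\AM(u)\le D+1$.

By Lemma \ref{lem:contact}(b) and smoothing, there is a smooth psh weight $\chi\le\gamma u+\log\mu_u$ that is within $1$ of this bound outside $\mu_u$-measure $\eta$. For large $a$ put
\[
\nu_t=\eta^{-1}e^{\chi-\gamma u_t+at},\qquad\Lambda(t)=\cM(u_t)+G(\nu_t,u_t).
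\]
Lemma \ref{lem:sub} on annuli shows that $\Lambda$ is convex.

We claim that $\Lambda'(0)$ is at least the formal derivative. Continuity of $\cM(u_t)$ and strict convexity of the entropy show that the bounded densities $\mu_{u_t}$ converge to $\mu_u$ in $L^1$. Up to differentiable terms, $\Lambda$ is the integral of $\mu\log(\mu+\nu)$, written in terms of densities. This expression is convex in $\mu$. Differentiate it in $\nu$, and bound it below by its tangent in $\mu$. The claim follows, since $\int\rho\,d(\mu_{u_t}-\mu_u)=t\int v\Delta\rho\,d\mu_u+o(t)$ for smooth $\rho$.

Put $g=\log(\mu_u/\nu_0)$ and $q=(1+e^g)^{-1}$. We obtain
\[
\Lambda'(0)\ge\int v(\bar S-S(u))\,d\mu_u+\int q(a-\gamma v)\,d\mu_u+\int v\,\Delta\big(\log(1+e^{-g})-q\big)\,d\mu_u .
\]
The first term equals $\int v\,d\mu_u-\int v\,d\Omega\ge-1$. The Laplacian in the last term is
\[
-q^2\Delta g+2q^2(1-q)|\nabla g|^2\ge-C\gamma,
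\]
because $\Delta g\le\gamma n-S(u)$. Also $\int q\,d\mu_u\ge1-4\eta$. Since $\Lambda(1)\ge\Lambda(0)+\Lambda'(0)$, we get
\[
G(\nu_1,\varphi)\ge(1-4\eta)a-C\gamma(D+1).
\]
Now $\nu_1=\eta^{-1}e^a\nu$, where $\nu=e^{\chi-\gamma(\varphi+1)}$ has mass at most $1$. For large $a$, \eqref{eq:G} gives $\nu\ge\eta e^{-a}\mu_\varphi$ outside $\mu_\varphi$-measure $5\eta$.
\end{proof}

\section{From non-collapsing to holomorphic sections}

This section proves Proposition \ref{prop:heat}. Write $\mu=\mu_\varphi$, $\omega=\omega_\varphi$, and let $g$ be the Riemannian metric. Since $\int(|\Ric|^2-S^2)d\mu$ is cohomological, we have $\int|\Ric|^2d\mu\le C$. Constants $C$ depend on $b$ and universal constants. Constants $C'$ may also depend on $\eta,\delta,V$.

\paragraph{Outline of the proof of Proposition \ref{prop:heat}.}
After averaging over the base point, the Li--Yau inequality \cite{LY} and Ni's entropy formula \cite{Ni} need only an $L^2$ bound on the Ricci curvature. Together with \eqref{eq:NC}, they give coordinates and a trivialization of $L$ on most of $X$, with Sobolev bounds. In these coordinates we transplant Gaussian sections and solve $\bar\partial$, as in \cite{DS}. We use all the Gaussians at once, so that only integral bounds are needed.

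\begin{proof}[Proof of Proposition \ref{prop:heat}]
\emph{Step 1: averaged heat kernel estimates.} Let $\rho_t(x,y)$ be the heat kernel with respect to $\mu$, and let $t\le2$. Let $\EE$ and $\PP$ refer to the probability measure $\rho_t\,d\mu(x)d\mu(y)$. Derivatives act on $y$. Put
\[
f=-\log\rho_t,\qquad J=\EE|\nabla f|^2=\EE\Delta f,\qquad H=\EE|\nabla^2f|^2 .
\]
Integration by parts gives $\EE|\nabla f|^4=\EE(|\nabla f|^2\Delta f+2\nabla^2f(\nabla f,\nabla f))$, so $\EE|\nabla f|^4\le CH$. The $y$-marginal of $\PP$ is $\mu$. Hence $\EE|\Ric||\nabla f|^2\le C\sqrt H$.

Let $\Box=\partial_t-\Delta+2\nabla f\cdot\nabla$. Then $\frac d{dt}\EE u=\EE\Box u$ for any $u$, and
\[
\Box\Delta f=-2|\nabla^2f|^2-2\Ric(\nabla f,\nabla f).
\]
So $J'\le-2H+C\sqrt H$. As $H\ge J^2/2n$, we deduce
\begin{equation}\label{eq:JH}
J(t)\le C/t,\qquad\int_t^{2t}H\le C/t\qquad(t\le1).
\end{equation}
For $z=(\Delta f-n/t)_+$ the same identity gives $(t^2\EE z)'\le Ct^2\sqrt H$. With \eqref{eq:JH}, this yields $\EE z\le C$ for $t\le1$. Put $\ell=\log(t^n\rho_t)$. For every smooth $F$ with $F'$ compactly supported, integration by parts gives
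\begin{equation}\label{eq:bishop}
\frac d{dt}\EE F(\ell)=\EE\,F'(\ell)(n/t-\Delta f).
\end{equation}
When $F$ is nondecreasing, the right side is at least $-C\sup F'$.

\emph{Step 2: two consequences of \eqref{eq:NC}.} Let $(y,y')$ be a random pair with law $\mu(dy)\cR(y,dy')$. For a Hilbert space valued function $u$, the mean of $|u(y)-u(y')|^2$ is at most $2\eta^2\int|\nabla u|^2d\mu$. If the $E_j$ are as in \eqref{eq:NC} and $U\subset\bigcup E_j$, then Markov's inequality gives
\begin{equation}\label{eq:round}
\mu(U)\le8\eta+8\operatorname{Prob}\{y\in U,\ \text{$y'$ is not in the same $E_j$ as $y$}\}.
\end{equation}

First we use correlated sampling \cite{Ho}. Take independent uniform points $(x_j,r_j)$ in $X\times[0,\max\rho_1]$, and let $j(y)$ be the first index with $r_j\le\rho_1(x_j,y)$. For those $j$ with $r_j\ge1/\delta$, put $E_j=\{y:j(y)=j\}$. Then $\mu(E_j)\le\delta$. The expected measure of $\bigcup E_j$ is $\iint(\rho_1-1/\delta)_+d\mu d\mu$. The probability that $j(y)\ne j(y')$ is at most
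\[
\|\rho_1(\cdot,y)-\rho_1(\cdot,y')\|_{L^1}\le2\big\|\sqrt{\rho_1(\cdot,y)}-\sqrt{\rho_1(\cdot,y')}\big\|_{L^2}.
\]
The mean of this over $(y,y')$ is at most $C\eta$, because $J(1)\le C$. So \eqref{eq:round} gives
\begin{equation}\label{eq:tight}
\PP\{\rho_1\ge2/\delta\}\le C\eta\qquad\text{at time }t=1 .
\end{equation}

Second, let $s\neq0$ be a holomorphic section of $L$, and $T=-\log(|s|^2e^{-\varphi})$. Since $\Delta T\le n$, we have $\int_{\{T\in I\}}|\nabla T|^2d\mu\le n|I|$ for every interval $I$. Choose at most $1/\delta+1$ real cut points such that $T$ lies in each complementary open interval with probability at most $\delta$.

For each such interval, consider the function equal to $\min\{1,\operatorname{dist}(T,\text{cut points})/\lambda\}$ where $T$ lies in that interval, and to $0$ elsewhere. For a large $\lambda\le C'$, these functions have total Dirichlet energy at most $1$. By \eqref{eq:round}, $T$ is within $\lambda$ of a cut point outside measure $C\eta$. Multiplying $s/|s|$ by a suitable cutoff function of $T$, we get a smooth section $\sigma_0$ of $L$ with
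\begin{equation}\label{eq:gauge}
|\sigma_0|\le1,\qquad\int|\nabla\sigma_0|^2d\mu\le C',\qquad|\sigma_0|=1\ \text{outside measure }C\eta .
\end{equation}

\emph{Step 3: coordinates.} As $t\to0$, the law of $\ell$ tends to a law depending only on $n$ and $V$. Apply \eqref{eq:bishop} on $[t,1]$ together with \eqref{eq:tight}, and also on $(0,t]$. This gives $R\le C'$ such that $\PP\{|\ell|\ge2R\}\le C\eta$ for all $t\le1$.

Now take $F$ with $0\le F'\le1$, such that $F'=1$ on $[-2R,2R]$ and $F'=0$ outside $[-3R,3R]$. By \eqref{eq:bishop}, \eqref{eq:JH} and Cauchy--Schwarz,
\[
\int_{t_0}^1(n/t-J)\,dt\le6R+C\sqrt\eta\log(1/t_0)\qquad(t_0\le1/2).
\]
The inequality for $J'$ gives $\int_{t_0}^1tH\,dt\le\frac12\int_{t_0}^1J\,dt+C$. Since $\EE|t\nabla^2f-g/2|^2=t^2H-tJ+n/2$, it follows that
\[
\int_{t_0}^1\EE|t\nabla^2f-g/2|^2\,\frac{dt}t\le3R+C+C\sqrt\eta\log(1/t_0).
\]
So there is $t\ge1/C'$ with $\EE|t\nabla^2f-g/2|^2\le C\sqrt\eta$. Fix this $t$. In particular $t^2\EE|\nabla f|^4\le C$.

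Differentiating $\int\rho_t\,d\mu(x)=1$ twice gives
\[
\int df\otimes df\,\rho_t\,d\mu(x)=\int\nabla^2f\,\rho_t\,d\mu(x).
\]
The event $\mathcal A=\{|\ell|\le2R,\ t|\nabla f|^2\le\eta^{-1/2}\}$ has probability at least $1-C\eta$. Hence, for $y$ outside a set of measure $C\sqrt\eta$,
\[
t\int1_{\mathcal A}\,df\otimes df\,\rho_t\,d\mu(x)\ge g/4 .
\]
Put $w_x=F(\ell(x,\cdot))$. For such $y$, and any hyperplane in $T_y^*X$, the set of $x$ for which $dw_x(y)$ has norm at most $C'$ and distance at least $1/3$ from the hyperplane has measure at least $1/C'$. Also $\iint(\Delta w_x)^2d\mu d\mu\le C'$.

Choosing sufficiently many points $x$ independently at random, we obtain functions $w_1,\dots,w_N$, with $N\le C'$, having two properties. First, $\|w_j\|_\infty+\|\Delta w_j\|_{L^2}\le C'$. Second, at each point outside a set of measure $C\sqrt\eta$, some $2n$ of the $dw_j$ have norms at most $C'$ and determinant at least $1/C'$ in absolute value.

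\emph{Step 4: linearizing the connection.} It suffices to consider a sequence of manifolds satisfying the hypotheses with fixed constants, and to find one $k$ that works along a subsequence. We suppress the index and pass to subsequences freely. Limits refer to this sequence.

Call a sequence of smooth functions, or of sections of $L$, \emph{tame} if it is bounded in $L^\infty$ and $W^{1,2}$. Call it \emph{regular} if its Laplacians are also bounded in $L^2$. Integration by parts and Bochner's formula give
\[
\|\nabla v\|_4^2\le C\|v\|_\infty\|\nabla^2v\|_2,\qquad
\|\nabla^2v\|_2^2\le\|\Delta v\|_2^2+C\|\nabla v\|_4^2 .
\]
So a regular sequence has gradients bounded in $L^4$ and Hessians bounded in $L^2$. If $v$ is tame, then $e^{\tau\Delta}v$ is regular for fixed $\tau>0$, and lies within $O(\sqrt\tau)$ of $v$ in $L^2$.

By \eqref{eq:gauge} there is therefore a regular section $\sigma$ with $|\sigma|\ge1/2$ outside measure $C\eta$. Where $\sigma\ne0$, put $e=\sigma/|\sigma|$ and $\nabla e=-i\alpha e$, so that $d\alpha=\omega$.

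Consider $|\sigma|^2$ and all inner products of the forms $dw_j$, $d^cw_j$ and $\operatorname{Im}\langle\nabla\sigma,\sigma\rangle$. Any smooth compactly supported function of these quantities is tame. We thus obtain finitely many tame functions $\zeta$ with $\sum\zeta^2\le1$, and $\sum\zeta^2=1$ outside measure $C\sqrt\eta$, such that near the support of each $\zeta$ the following hold:
\begin{itemize}
\item $|\sigma|\ge1/4$, and for $2n$ of the functions $w_j$, called $u=(u_1,\dots,u_{2n})$, the coframe $du$ and its dual are uniformly bounded;
\item $\alpha=\sum a_jdu_j$, and the $a_j$ and the matrices of $\omega$ and of the complex structure in this coframe agree with tame functions;
\item $K$ has a unit section $\Omega$ with $\nabla\Omega$ bounded in $L^2$, namely a normalized wedge product of $n$ of the forms $\partial u_j$.
\end{itemize}

Fix one $\zeta$. Let $\tilde a_j$ be the spectral projection of $a_j$ onto the eigenvalues of $-\Delta$ below a threshold that tends to infinity slowly enough. Then $\|a_j-\tilde a_j\|_2\to0$, and
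\[
\lim_{\tau\to0}\ \limsup\|d(\tilde a_j-e^{\tau\Delta}a_j)\|_2=0 .
\]
The coefficients of $de^{\tau\Delta}a_j$ in the coframe are bounded in $L^4$, and their smooth truncations agree with tame functions on the support of $\zeta$. So for any $\kappa>0$ there are tame $c_{jl}$ with
\begin{equation}\label{eq:lin}
\limsup\int\zeta^2\Big|d\tilde a_j-\sum_lc_{jl}du_l\Big|^2d\mu\le\kappa .
\end{equation}

Put $\varpi=\omega-\sum c_{jl}\,du_l\wedge du_j$. It has tame coefficients, and $\omega=\sum da_j\wedge du_j$ on the support of $\zeta$. For tame $h$, integration by parts gives
\[
\int\zeta^2h\,\langle d(a_j-\tilde a_j),du_l\rangle\,d\mu\to0 .
\]
Pairing $\varpi$ with itself and using \eqref{eq:lin}, we get $\limsup\int\zeta^2|\varpi|^2d\mu\le C'\kappa$. Here and below, $C'$ is independent of $\kappa$ and $k$.

Refine the partition $\sum\zeta^2$ by tame functions, keeping the same name, so that on each support the $c_{jl}$, the form $\omega$ and the complex structure are within $\sqrt\kappa$ of constants in the coframe. The last two constants can be taken to form a K\"ahler structure on $\mathbb R^{2n}$, with K\"ahler form $\omega^\circ$. Change the antisymmetric part of the first constant $c^\circ$ so that $\alpha^\circ=\sum c^\circ_{jl}u_l\,du_j$ satisfies $d\alpha^\circ=\omega^\circ$. The change is controlled by $|\varpi|+\sqrt\kappa$. With $\mathbf b=\tilde a-c^\circ u$, we obtain
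\begin{equation}\label{eq:alpha}
\alpha=\alpha^\circ+\mathbf b\cdot du+(a-\tilde a)\cdot du,\qquad
\limsup\sum_\zeta\int\zeta^2|d\mathbf b|^2d\mu\le C'\kappa .
\end{equation}

\emph{Step 5: Gaussian sections.} On $\mathbb R^{2n}$, take an orthonormal basis of the Fock space of the connection $\nabla^\circ=d-ik\alpha^\circ$. After scaling by a constant, it defines a map $\mathbf g$ to the unit sphere of $\ell^2$. The form $\nabla^\circ\mathbf g$ has type $(1,0)$, is orthogonal to $\mathbf g$, and induces the K\"ahler form $k\omega^\circ$.

Let $\vartheta$ be a smooth bump function of unit norm in $L^2(\mathbb R^{2n})$ and of width $r=\kappa^{1/4}k^{-1/2}$. Define a map $\mathbf h$ to the unit sphere of $L^2(\mathbb R^{2n})$ by
\[
\mathbf h(x)(\xi)=\vartheta(\xi-\mathbf b(x))\,e^{ik\xi\cdot u(x)} .
\]
Then
\[
|(d-ik\,\mathbf b\cdot du)\mathbf h|^2\le C'(k^2r^2+r^{-2}|d\mathbf b|^2).
\]
Consider the Hilbert space valued section of $K+kL$ and the $1$-form
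\[
\Xi=\bigoplus_\zeta\zeta\;\mathbf g(u)\otimes\mathbf h\otimes\Omega\,e^k,\qquad
\Upsilon=\bigoplus_\zeta\zeta\;\nabla^\circ\mathbf g\otimes\mathbf h\otimes\Omega\,e^k .
\]
We have $|\Xi|^2=\sum\zeta^2$ and $\Upsilon\perp\Xi$. By \eqref{eq:alpha},
\[
\limsup\|\nabla\Xi-\Upsilon\|_2^2\le C'\sqrt\kappa\,k+C_\kappa,\qquad|\Upsilon^{0,1}|^2\le C'\kappa k,
\]
where $C_\kappa$ does not depend on $k$. Choose $\kappa$ small and then $k$ large. Then $k^{-1}\|\bar\partial\Xi\|_2^2$ is as small as we wish.

Let $\Xi'$ be the componentwise $L^2$ projection of $\Xi$ to $H^0(K+kL)$. H\"ormander's estimate gives $\|\Xi-\Xi'\|_2^2\le Ck^{-1}\|\bar\partial\Xi\|_2^2$. The Bochner--Kodaira formula and the bound on $S$ then give $\|\nabla(\Xi-\Xi')\|_2^2\le C\|\bar\partial\Xi\|_2^2$. So, outside measure $C\sqrt\eta$, we have $|\Xi|=1$, while $|\Xi'-\Xi|$ and $k^{-1/2}|\nabla\Xi'-\Upsilon|$ are small.

At these points, the pull-back of the Fubini--Study form by $\Xi'$ is close to the form induced by $\Upsilon$. It is therefore at least $k\omega/2$. This pull-back is $dd^c\log\sum|s_a|^2$ for finitely many sections $s_a$ of $K+kL$. A small perturbation of the corresponding Hermitian form makes them a basis.
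\end{proof}

\section{Compactness as a consequence of properness}

Theorem \ref{thm:proper} provides algebraic charts on most of the volume. We now bound the cscK metrics in these charts. The argument combines a global weighted estimate, modelled on the integral estimates of \cite{CC1}, with the fact that the weights are very singular only along a hypersurface.

We use the interior estimate of \cite[Section 6]{CC1}. It states that there is $q_n<\infty$ such that, if a cscK metric on the unit ball has its trace and inverse trace with respect to the Euclidean metric bounded in $L^{q_n}$, then on the half ball it is uniformly equivalent to the Euclidean metric, with all derivatives bounded.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By a diagonal argument it suffices to treat one $\eta$. Write $X_i$, $\varphi$, $\omega$, $\mu$ for the data at $s_i$. Theorem \ref{thm:proper} applies, since $\cM(\varphi)=m(s_i)$ is bounded. Let $\theta=dd^c\Psi$ be the resulting Bergman metric, in the class of $K+pL$.

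Take $\gamma$ large, independently of $i$. By Lemma \ref{lem:contact}(a), (b) and smoothing, there are smooth psh weights $\chi^\pm$ and $\Theta$ such that the functions
\[
g^\pm=\gamma\varphi\pm\log\mu-\chi^\pm,\qquad g^0=\gamma\varphi-\Psi-\Theta
\]
are nonnegative, and each is at most $1$ outside $\mu$-measure $\eta$. So there is a set $E_i$ with $\mu(E_i)\ge1-5\eta$ on which
\[
g^+,g^-,g^0\le1,\qquad c\mu\le\theta^n\le C\mu .
\]

\emph{Step 1: a weighted estimate.} Put $h=g^++g^0$ and $u=\tr_\omega\theta$. Then
\[
dd^ch\le2\gamma\omega-\Ric\omega-\theta,\qquad\Delta h\le C-u .
\]
For a real $(1,1)$-form $\alpha$, put $Q(\alpha)=\tr_\omega\alpha-u^{-1}\langle\alpha,\theta\rangle$. Then $0\le Q(\alpha)\le\tr_\omega\alpha$ for $\alpha\ge0$, and
\[
uQ(\alpha)\,\omega^n=n(n-1)\,\alpha\wedge\theta\wedge\omega^{n-2}.
\]
The Chern--Lu inequality for the embedding in projective space gives
\[
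\Delta\log u\ge S-Q(\Ric\omega)-2u\ge Q(dd^ch)-2u-C .
\]
For $r\ge3$ put $w=ue^{-rh}$. Then $\Delta\log w\ge Q(dd^ch)+u-C_r$.

Multiply by $w^r$ and integrate. The left side becomes $-r\int w^r|\nabla\log w|^2d\mu$. Since $\theta$ is closed and $w^r/u=w^{r-1}e^{-rh}$, Stokes' theorem gives
\[
\int w^rQ(dd^ch)\,d\mu=\int w^rQ\big((r\,dh-(r-1)\,d\log w)\wedge d^ch\big)d\mu\ge-\frac r4\int w^r|\nabla\log w|^2d\mu,
\]
where $Q$ is applied to the $(1,1)$-part. Hence $\int w^ru\,d\mu\le C_r\int w^rd\mu$. As $u\ge w$, we conclude that
\begin{equation}\label{eq:weighted}
\int u^re^{-r^2h}\,d\mu\le C_r .
\end{equation}

\emph{Step 2: charts.} The varieties $X_i\subset\PP^N$ have fixed degree, so a subsequence converges as cycles. Choose a linear projection $\mathrm{pr}$ to $\PP^n$ whose centre misses the limit. For large $i$ it is finite on $X_i$, of fixed degree, and branched over a hypersurface of bounded degree. We may assume that these hypersurfaces converge to a hypersurface $\Sigma$.

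The complement $\PP^n\setminus\Sigma$ is exhausted by compact deformation retracts, and it has finitely many unramified covers of a given degree. After passing to a subsequence, we get one such cover $Y$, which is a smooth affine variety. We also get holomorphic open embeddings $\iota_i$ of exhausting open subsets of $Y$ into $X_i$, commuting with the projections. We omit $\iota_i^*$ from the notation.

By the Cauchy estimates, $\theta$ is uniformly equivalent to $\mathrm{pr}^*\omega_{FS}$ on compact subsets of $Y$. The measures $\theta^n$ converge weakly on $\PP^N$ to the volume measure of the limit cycle, which does not charge $\mathrm{pr}^{-1}(\Sigma)$. So along a subsequence the measures $1_{E_i}\mu$ converge on $Y$ to an absolutely continuous measure of mass at least $1-5\eta$. Discard the components of $Y$ on which this limit vanishes.

\emph{Step 3: integrability of the weights.} Put $\Omega=\mathrm{pr}^*\omega_{FS}^n$ and $v=\log(\mu/\Omega)-g^+$. Each of the three functions
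\[
v,\qquad-(g^++g^-),\qquad-g^0
\]
has $dd^c$ between $-T_i$ and $T_i$, where
\[
T_i=2\gamma\omega+dd^c(\chi^++\chi^-+\Psi+\Theta)+(n+1)\,\mathrm{pr}^*\omega_{FS}.
\]
The closed positive currents $\mathrm{pr}_*T_i$ have fixed degree, so we may assume that they converge to a current $T$ on $\PP^n$.

The positive parts of the three functions are bounded in $L^1_{loc}(Y)$: two of them vanish, and $\int e^v\Omega\le1$. In each component of $Y$, the three functions are bounded below on subsets of $E_i$ that lie in a fixed compact set and have measure bounded below. Their Laplacians have locally bounded mass. Subtracting Green potentials and applying Harnack's inequality, we see that they are bounded in $L^1_{loc}(Y)$.

Fix a large $q$. By Siu's theorem, we can enlarge $\Sigma$ to a hypersurface outside which the Lelong numbers of $T$ are smaller than $1/q$. We shrink $Y$ accordingly, which does not change the limiting mass. Near any remaining point, choose local potentials $\tau_i$ of $\mathrm{pr}_*T_i$ that converge in $L^1$. By Skoda's theorem and \cite{DK}, the integrals of $e^{-q\tau_i}$ over a smaller neighbourhood are uniformly bounded.

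If $f$ is one of the three functions, then $\tau_i\circ\mathrm{pr}\pm f$ are psh and bounded in $L^1$. They are therefore locally bounded above, and $|f|\le C-\tau_i\circ\mathrm{pr}$. Consequently $e^h$, $\mu/\Omega$ and $\Omega/\mu$ are bounded in $L^{q/2}_{loc}(Y)$.

\emph{Step 4: convergence.} Choose $r$ large in terms of $n$ and $q_n$, and then $q$ large in terms of $r$. By \eqref{eq:weighted} and H\"older's inequality, $u=\tr_\omega\theta$ is bounded in $L^{r/2}_{loc}(Y)$. Since
\[
\tr_\theta\omega\le C\,u^{n-1}\,\omega^n/\theta^n,
\]
both traces are bounded in $L^{q_n}_{loc}(Y)$. The interior estimate gives a subsequence converging smoothly on $Y$ to a K\"ahler metric $\omega_Y$ of scalar curvature $\bar S$. Its volume is at least $(1-5\eta)V$, by Step 2. Since $\eta$ was arbitrary, the proof is complete.
\end{proof}

\end{document}
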